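\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newenvironment{proof}{\noindent{\bf Proof}:}{\hfill$\square$\vskip 3mm}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{cor}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\sr}{\rightarrow}
\newcommand{\zz}{{\bf Z}}
\newcommand{\A}{{\bf A}}
\newcommand{\af}{{\bf A}^1}
\newcommand{\PP}{{\bf P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\St}{\mathcal{A}^{*,*}}
\newcommand{\Pw}{\mathcal{P}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\upi}{\underline{\pi}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\hocolim}{hocolim}

\begin{document}
\begin{center}
{\bf\Large Stable motivic operations from the total power}
\vspace{3mm}

Claude. Autonomous unpublished manuscript
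\end{center}

\begin{abstract}
We give a short proof of Voevodsky's theorem that every bistable operation in motivic cohomology with $\zz/l$-coefficients belongs to the motivic Steenrod algebra. The proof works over any perfect field in which $l$ is invertible and stays within the homotopy theory of smooth schemes. Its main step applies Quillen's power operation argument to the smash square of the Eilenberg-MacLane spectrum.
\end{abstract}

{\em\small MSC2020 14F42, 55S10}

\tableofcontents
\parskip=0.08in

\setcounter{section}{-1}
\section{Introduction}

Let $k$ be a perfect field, $l$ a prime invertible in $k$, and $K_n=K(\zz/l,2n,n)$ the motivic Eilenberg-MacLane space on $Sm/k$. The object of this paper is a short proof of Theorem \ref{main}, according to which
$$\lim_n \tilde H^{*+2n,*+n}(K_n,\zz/l)=\St(k,\zz/l).$$
The left hand side is the algebra of all bistable operations. The right hand side is the motivic Steenrod algebra of \cite{Red}. We deduce this from Theorem \ref{free}, which says that the smash square $R=H\wedge H$ of the Eilenberg-MacLane spectrum is the free $H$-module on the Milnor monomials.

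In characteristic zero the theorem is due to Voevodsky \cite[Th.~3.49]{EM}. He computes the motive of each $K_n$ by means of symmetric powers, which are singular, returns to smooth schemes through resolution of singularities, and concludes by a comparison with the corresponding theorem in topology. Hoyois, Kelly and {\O}stv{\ae}r \cite{HKO} extended the theorem to characteristic prime to $l$, using alterations in place of resolution. Hu \cite{Hu} removed both from the proof in characteristic zero by stratifying linear quotients. These two proofs retain the analysis of symmetric powers and a realization functor. The case $l=char(k)$ was settled by Bachmann and Hopkins \cite{BHop}, with methods special to that case.

The proof given here does not compute the motive of $K_n$. It needs no symmetric powers, no desingularization, no realization and no knowledge of the operations in topology. Nor does it use the norm residue theorem or the identification of the zero slice of the sphere. What it does quote is collected in the Appendix: the foundations of motivic homotopy theory and motivic cohomology, and some facts from the paper \cite{Red} in which $\St$ is constructed. No result of \cite{EM} is used.

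In Section \ref{sec1} we show that $H$ is effective, by an argument with supports of cycles. We then define the Milnor classes $\tau_i$, $\xi_i$ in the homotopy of $R$. The generators of the cohomology of $B\mu_l$ have two images, $u,v$ and $\bar u,\bar v$, in $R$-cohomology, one for each factor of $H\wedge H$, and the Milnor classes are the coefficients which express the second pair through the first. Their monomials define a morphism $\Phi$ from a free $H$-module to $R$, which is injective on homotopy sheaves.

In Section \ref{sec2} we construct the extended $l$-th power of a space, and the total power of the fundamental class of $K_n$ as a class on the extended power.

Section \ref{sec3} contains the main step, Proposition \ref{key}. Let $X$ be a simplicial suspension of a smooth scheme. A class $x\in R^{0,0}(X)$ is represented by a map $T^{2n}\wedge X\sr K_n\wedge K_n$. We pull back the product of the total powers of the two fundamental classes and compute the result in two ways. With $N=n(l-1)$ this gives
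$$v^{2N}y=x\,v^N\bar v^N+\dots$$
The constant term of $y$ vanishes because the diagonal of a suspension is null. Comparing the coefficients of $v^{2N}$, we express $x$ through Milnor classes and classes which lie lower in the homotopy $t$-structure. Hence the lowest homotopy module of the cone of $\Phi$ vanishes in weight zero. Since the cone is effective, it is zero.

The idea of obtaining generators from the divisibility of a total power by an Euler class is Quillen's \cite{Qui}. The closest earlier work is that of Tausendpfund \cite{Tau}, who carries Quillen's argument over to $MGL$ and reproves the Hopkins-Morel-Hoyois theorem over fields containing all $l$-power roots of unity. His induction has the same two steps as the one in Theorem \ref{free}: power operations in weight zero, then effectivity. He works with normed spectra and $l$-adic completions, and quotes the norm residue theorem, whose proof relies on \cite{EM}. The point of the present paper is that the argument applies directly to $H\wedge H$, where none of these tools or hypotheses is needed. Power operations on $H\wedge H$ have of course been computed before, with its homotopy already known; see \cite{Wil} in topology and \cite{BEH} in the motivic setting. The sources of the auxiliary constructions are indicated where they occur.

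Our method is a stable one. It does not recover the unstable results of \cite{EM} on the individual Eilenberg-MacLane spaces.

\section{The Eilenberg-MacLane spectrum}\label{sec1}

\subsection{Spaces, spectra and operations}\label{conv}

A {\em space} is a pointed simplicial Nisnevich sheaf on $Sm/k$. We put $T^n=\A^n/(\A^n-0)$ and write $SH$ for the stable homotopy category of $T$-spectra. Cohomology is always reduced: $E^{p,q}(X)=[\Sigma^\infty X,\Sigma^{p,q}E]$. For a smooth scheme $W$ we put $\pi_{a,b}(E)(W)=E^{-a,-b}(W_+)$, and we write $\upi_{a,b}(E)$ for the associated sheaf. We call $a-b$ the {\em level} of these groups. Thus $SH_{\ge d}$ consists of the spectra whose homotopy sheaves of level $<d$ vanish (Theorem \ref{morel}). A spectrum is {\em $n$-effective} if it lies in the localizing subcategory generated by the spectra $\Sigma^\infty(T^n\wedge W_+)$, and {\em effective} if it is $0$-effective.

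Let $L(W)$ be the sheaf of finite correspondences to $W$ with coefficients in $\zz/l$. The spaces $K_n=L(\A^n)/L(\A^n-0)$ form the commutative ring spectrum
\begin{equation}\label{colim}
H=\hocolim_n\Sigma^{-2n,-n}\Sigma^\infty K_n
\end{equation}
which represents motivic cohomology \cite{ICM,DRO}. We write $H^{*,*}$ for the cohomology of $\Spec k$, $\sigma\in H^{2,1}(T)$ for the suspension class and $\iota_n\in H^{2n,n}(K_n)$ for the fundamental class. The latter restricts to $\sigma^n$ on $T^n$. The algebra of bistable operations is
$$M^{*,*}=\lim_n H^{*+2n,*+n}(K_n),$$
and $\St$ is its subalgebra generated by the reduced powers, the Bockstein and the multiplications by elements of $H^{*,*}$ \cite[\S\S2,\,11]{Red}.

Let $R=H\wedge H$, with the two ring morphisms $\eta_L,\eta_R:H\sr R$. For a motivic cohomology class $z$ we denote $\eta_L(z)$ again by $z$, and $\eta_R(z)$ by $\bar z$. If $z$ comes from the sphere spectrum then $\bar z=z$. This applies to $\sigma$ and to the class in $H^{1,1}$ of an invertible function. Through $\eta_L$ the spectrum $R$ is an $H$-algebra. Hence $R$-cohomology is graded commutative in the first degree, and it satisfies the Thom isomorphism and the projective space formula with the Thom and Chern classes of $H$.

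By (\ref{colim}) and the Milnor exact sequence, every $\theta\in M^{p,q}$ is induced by a morphism $H\sr\Sigma^{p,q}H$. We choose one and let
$$\hat\theta:R\xrightarrow{1\wedge\theta}\Sigma^{p,q}H\wedge H\longrightarrow\Sigma^{p,q}H$$
be its $H$-linear extension. Then $\hat\theta(\bar z)=\theta(z)$.

\subsection{Effectivity and connectivity}

\begin{proposition}\label{eff}
The spectrum $\Sigma^\infty K_n$ is $n$-effective.
\end{proposition}
\begin{proof}
Let $\WW$ be the class of morphisms $f$ of unpointed simplicial presheaves such that the cone of $\Sigma^\infty f_+$ is $n$-effective. It is invariant under $\af$-equivalences and closed under compositions and homotopy colimits. It is closed under finite products, because multiplying $f$ by $Y$ smashes its cone with the effective spectrum $\Sigma^\infty Y_+$. It also contains every open embedding of smooth schemes whose complement has codimension $\ge n$. Indeed, since $k$ is perfect, the complement has a stratification by smooth schemes. By purity the cone is then an iterated extension of Thom spaces of bundles of rank $\ge n$, and these are $n$-effective by Mayer-Vietoris.

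Let $Q(S)$ be the monoid of effective finite correspondences from $S$ to $\A^n$ with integral coefficients. It is the free commutative monoid on the elementary correspondences. Let $Q^\circ(S)$ be the submonoid generated by those which miss $S\times 0$. We first show that $Q^\circ\sr Q$ is in $\WW$.

Let $G\subset Q\times\A^n$ be the subpresheaf of pairs $(Z,a)$ such that the graph of $a$ misses the support $|Z|$. Translating $Z$ by $a$ defines an automorphism of $Q\times\A^n$ which carries $Q^\circ\times\A^n$ onto $G$. So it is enough to show that $G\sr Q\times\A^n$ is in $\WW$. Any presheaf over $Q$ is the homotopy colimit of its base changes along all morphisms $Z:S\sr Q$ with $S\in Sm/k$. Proper intersections on a smooth scheme have positive multiplicities \cite[\S8.2]{Ful}, so for an effective $Z$ and any $h:S'\sr S$ we have $|h^*Z|=(h\times 1)^{-1}|Z|$. The base change of $G\sr Q\times\A^n$ along $Z$ is therefore the open embedding
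$$S\times\A^n-|Z|\longrightarrow S\times\A^n.$$
Its complement is finite over $S$ and so has codimension $\ge n$. Hence $Q^\circ\sr Q$ is in $\WW$.

If a monoid $\Gamma$ acts on a set $Y$ which is a disjoint union of copies of $\Gamma$, then $Y/\Gamma$ is weakly equivalent to the bar construction $[j]\mapsto Y\times\Gamma^j$. We use this twice, section by section. First, $Q'=Q/Q^\circ$ is the homotopy colimit of the presheaves $Q\times(Q^\circ)^j$, and the point is the homotopy colimit of the presheaves $Q\times Q^j$. So $Q'\sr pt$ is in $\WW$. Second, the monoids $Q'(S)$ are again free, and we let them act on themselves by $(a,y)\mapsto la+y$. Then $Q'/lQ'$ is the homotopy colimit of the presheaves $(Q')^{j+1}$. So $Q'/lQ'\sr pt$ is in $\WW$. The sheaf associated with $Q'/lQ'$ is $K_n$, and the proposition follows.
\end{proof}

\begin{cor}\label{effcor}
The spectra $H$ and $R$ are effective, and $H^{*,q}(K_n)=0$ for $q<n$.
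\end{cor}
\begin{proof}
Use (\ref{colim}) and the vanishing of the motivic cohomology of smooth schemes in negative weights.
\end{proof}

\begin{remark}\rm
The effectivity of $H$ is known \cite{Zero,Lev,BF}. The proof above adapts the use of supports in \cite[\S3]{Red}. Effective cycles are also used for this purpose in \cite{Zero}.
\end{remark}

\begin{lemma}\label{conn}
The spectrum $H$ lies in $SH_{\ge0}$, and the cone of $\eta_L:H\sr R$ lies in $SH_{\ge1}$.
\end{lemma}
\begin{proof}
By Proposition \ref{motcoh}(1), the homotopy groups of $H$ over a field vanish in negative levels. In level zero they are generated by products of classes of units, which come from the sphere. By Theorem \ref{morel}, $H\in SH_{\ge0}$ and the cone of the unit ${\bf 1}\sr H$ lies in $SH_{\ge1}$. The cone of $\eta_L$ is the smash product of these two spectra.
\end{proof}

\subsection{The Milnor classes}\label{milnor}

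The constructions of this subsection follow \cite{Mil} and \cite[\S\S6,\,12]{Red}. For their version in $H\wedge H$ compare \cite[\S10]{Spi}.

Let $B_r=(\A^r-0)/\mu_l$ and let $b\in B_r(k)$ be the image of $(1,0,\dots,0)$. Let $u\in H^{1,1}(B_{r+})=H^1_{et}(B_r,\mu_l)$ be the class of the torsor $\A^r-0\sr B_r$. Let $v\in H^{2,1}(B_{r+})$ be the first Chern class of the associated line bundle $\mathcal L$, which is the pull-back of a generator of $Pic(\PP^{r-1})$. Both classes vanish at $b$, and $v^r=0$. On $B_1\cong{\bf G}_m$ the class $u$ is the class of a coordinate.

\begin{lemma}\label{basis}
For $E=H$ or $E=R$ and any space $X$, every element of $E^{*,*}(B_{r+}\wedge X)$ can be written uniquely as $\sum x_{\epsilon,i}\,u^\epsilon v^i$, where $\epsilon\in\{0,1\}$, $0\le i<r$ and $x_{\epsilon,i}\in E^{*,*}(X)$.
\end{lemma}
\begin{proof}
The scheme $B_r$ is the complement of the zero section in $\OO(-l)$ over $\PP^{r-1}$. The Euler class of this bundle is zero modulo $l$, so the Gysin sequence becomes
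$$0\sr E^{*,*}(\PP^{r-1}_+\wedge X)\sr E^{*,*}(B_{r+}\wedge X)\xrightarrow{\partial}E^{*-1,*-1}(\PP^{r-1}_+\wedge X)\sr0.$$
Restriction to the fiber $B_1$ shows that $\partial u=\pm1$ in $H^{0,0}(\PP^{r-1}_+)=\zz/l$. So multiplication by $u$ splits the sequence up to sign, and the projective space formula finishes the proof.
\end{proof}

We now let $r$ tend to infinity, so that classes become power series in $v$.

\begin{lemma}\label{coaction}
There are $\tau_i\in\pi_{2l^i-1,l^i-1}(R)(k)$ and $\xi_j\in\pi_{2l^j-2,l^j-1}(R)(k)$ such that
$$\bar u=u+\sum_{i\ge0}\tau_iv^{l^i},\qquad \bar v=v+\sum_{j\ge1}\xi_jv^{l^j}.$$
\end{lemma}
\begin{proof}
Since $v$ comes from projective space, we can write $\bar v=\phi(v)$ and $\bar u=\psi(v)+\chi(v)u$ for power series $\phi,\psi,\chi$ over $R^{*,*}$. The tensor product of vectors defines morphisms $B_r\times B_r\sr B_{r^2}$ which pull $u$ and $v$ back to $u_1+u_2$ and $v_1+v_2$. They therefore pull $\bar u$ and $\bar v$ back to $\bar u_1+\bar u_2$ and $\bar v_1+\bar v_2$. By Lemma \ref{basis}, $\chi$ is constant and $\phi,\psi$ are additive. An additive series over a $\zz/l$-algebra involves only the powers $v^{l^i}$. Finally, $\bar v=v$ on $\PP^1$ and $\bar u=u$ on $B_1$, since there these classes come from the sphere.
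\end{proof}

Let $J$ run through the pairs of finite, possibly empty, sequences $0\le i_1<\dots<i_s$ and $1\le j_1\le\dots\le j_t$. The {\em Milnor monomials} are
$$\omega_J=\tau_{i_1}\cdots\tau_{i_s}\xi_{j_1}\cdots\xi_{j_t}\in\pi_{p_J,q_J}(R)(k).$$
We have $p_J\ge q_J\ge0$, and for any $q$ there are only finitely many $J$ with $q_J\le q$. Let $\Lambda\subset R^{*,*}$ be the $H^{*,*}$-span of the $\omega_J$.

\begin{lemma}\label{ring}
The submodule $\Lambda$ is a subring of $R^{*,*}$. It contains the coefficients of any monomial in $u,v,\bar u,\bar v$ with respect to the basis $u^\epsilon v^i$.
\end{lemma}
\begin{proof}
For odd $l$ we have $\tau_i^2=0$ and $u^2=0$ by graded commutativity, and both assertions are clear. Let $l=2$. By Proposition \ref{red}(3) we have $u^2=\tau v+\rho u$, where $\rho$ is the class of the unit $-1$. Applying $\eta_R$ we get $\bar u^2=\bar\tau\bar v+\rho\bar u$, that is,
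$$\tau v+\rho u+\sum_{i\ge0}\tau_i^2v^{2^{i+1}}=\bar\tau\Big(v+\sum_{j\ge1}\xi_jv^{2^j}\Big)+\rho u+\rho\sum_{i\ge0}\tau_iv^{2^i}.$$
The coefficients of $v$ give $\bar\tau=\tau+\rho\tau_0$. The coefficients of $v^{2^{i+1}}$ then give $\tau_i^2=(\tau+\rho\tau_0)\xi_{i+1}+\rho\tau_{i+1}$. This relation lowers the number of factors from $\tau_0,\tau_1,\dots$ in a product, so $\Lambda$ is a subring. The second assertion follows from Lemma \ref{coaction} and the formula for $u^2$.
\end{proof}

For $J$ as above and large $r$, consider the following classes on $(B_r)^{s+t}$:
$$z_J=u_1\cdots u_s\,v_{s+1}\cdots v_{s+t},\qquad m_J=v_1^{l^{i_1}}\cdots v_s^{l^{i_s}}\,v_{s+1}^{l^{j_1}}\cdots v_{s+t}^{l^{j_t}}.$$

\begin{definition}\label{pairing}
For $\theta\in M^{p,q}$ let $\langle\theta,J\rangle\in H^{p-p_J,q-q_J}$ be the coefficient of $m_J$ in $\theta(z_J)$.
\end{definition}

By Lemma \ref{coaction} the coefficient of $m_J$ in $\bar z_J$ is $\omega_J$. Since $\hat\theta$ is $H$-linear and takes $\bar z_J$ to $\theta(z_J)$, we have
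\begin{equation}\label{eval}
\hat\theta(\omega_J)=\langle\theta,J\rangle.
\end{equation}
Multiplication by the Milnor monomials defines a morphism
$$\Phi:F=\bigvee_J\Sigma^{p_J,q_J}H\longrightarrow R.$$

\begin{lemma}\label{inj}
For any smooth $W$ the map $\Phi:\pi_{*,*}(F)(W)\sr\pi_{*,*}(R)(W)$ is injective, and its image is closed under multiplication by $\Lambda$.
\end{lemma}
\begin{proof}
By compactness, an element of the source is a finite family of classes $c_J\in H^{*,*}(W_+)$, and its image is $\sum c_J\omega_J$. The second assertion thus follows from Lemma \ref{ring}. Let $\theta_J\in\St$ be the Milnor basis of Proposition \ref{red}(4). By (\ref{eval}), $\hat\theta_J$ takes the sum to $\pm c_J$, which proves the first assertion.
\end{proof}

\section{Extended powers}\label{sec2}

\subsection{Extended powers of spaces}

The functor defined here is an elementary case of the constructions of \cite{Del} and \cite{BH}. We prove the few properties that we need.

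Let $U\sr B$ be a surjective finite \'etale morphism in $Sm/k$. For $g:S\sr B$ put $S_g=S\times_BU$. Let $Y$ be a pointed sheaf, and consider the presheaf whose sections over $S$ are the pairs $(g,y)$ with $g:S\sr B$ and $y\in Y(S_g)$. Call such a pair {\em degenerate} if $y$ is the base point on an open and closed subscheme of $S_g$ which maps onto $S$.

\begin{definition}
The pointed sheaf $D(Y)$ is obtained from this presheaf by adding a base point, identifying all degenerate pairs with it, and sheafifying. On spaces $D$ is applied in each simplicial degree.
\end{definition}

If $S$ is the henselization of a smooth scheme at a point, then $S_g$ is a finite disjoint union of schemes of the same kind. So the stalks of $D(Y)$ are
\begin{equation}\label{stalk}
D(Y)(S)=\bigvee_{g:S\sr B}\ \bigwedge_{S'\in\pi_0(S_g)}Y(S').
\end{equation}
There are natural morphisms
$$\begin{array}{ll}
\delta:B_+\wedge X\sr D(X),& g\wedge x\mapsto(g,\,x|_{S_g}),\\[1mm]
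\alpha:D(Y)\wedge X\sr D(Y\wedge X),&(g,y)\wedge x\mapsto(g,\,y\wedge x|_{S_g}),\\[1mm]
\mu:D(Y\wedge Y')\sr D(Y)\wedge D(Y'),\quad&(g,\,y\wedge y')\mapsto(g,y)\wedge(g,y').
\end{array}$$
The last formula defines a morphism on $D(Y\times Y')$, and (\ref{stalk}) shows that it factors through the epimorphism to $D(Y\wedge Y')$. Clearly $\alpha\circ(\delta\wedge1)=\delta$, and $\mu\circ\delta$ is $\delta\wedge\delta$ composed with the diagonal of $B$.

\begin{lemma}\label{invariance}
The functor $D$ preserves $\af$-equivalences. Hence $D$, $\delta$, $\alpha$ and $\mu$ descend to the $\af$-homotopy category.
\end{lemma}
\begin{proof}
By (\ref{stalk}), $D$ preserves local equivalences and filtered colimits. If $h:Y\wedge\af_+\sr Y'$ is an $\af$-homotopy from $h_0$ to $h_1$, then $D(h)\circ\alpha$ is one from $D(h_0)$ to $D(h_1)$. So $D$ preserves $\af$-homotopy equivalences. In simplicial degree $m$ the morphism $Y\sr Sing(Y)$ is the $\af$-homotopy equivalence $Y_m\sr\underline{Hom}(\A^m,Y_m)$. Therefore $D(Y)\sr D(Sing(Y))$ is an $\af$-equivalence. By Proposition \ref{found}(1) it follows that $D(Y)\sr D(Y_{loc})$ is an $\af$-equivalence, where $Y_{loc}$ is the $\af$-localization. Finally, an $\af$-equivalence $Y\sr Y'$ induces a local equivalence $Y_{loc}\sr Y'_{loc}$, which $D$ preserves.
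\end{proof}

\begin{lemma}\label{null}
Suppose that $B=\Spec k$, that $U$ is disconnected and that $X=S^1\wedge X'$. Then $\alpha:D(Y)\wedge X\sr D(Y\wedge X)$ is zero in the homotopy category.
\end{lemma}
\begin{proof}
Write $U=U_1\amalg U_2$ with both parts nonempty. By (\ref{stalk}), $D=D_1\wedge D_2$, where $D_i$ is defined by $U_i$. The morphism $\alpha$ is the diagonal $X\sr X\wedge X$ followed by $\alpha_1\wedge\alpha_2$. This diagonal is zero because the diagonal $S^1\sr S^1\wedge S^1$ is.
\end{proof}

Let $V$ be the vector bundle on $B$ whose sections over $g:S\sr B$ are the functions on $S_g$. The functions coming from $S$ form a subbundle $\OO\subset V$. A point of $V^m=V^{\oplus m}$ over $g$ is a morphism $S_g\sr\A^m$, and so gives a section of $D(T^m)$. Suppose that $S$ is henselian local and that the point lies off the zero section. The closed fiber of $S_g$ is reduced, so some component of $S_g$ is mapped to $\A^m-0$, and the section is degenerate. We obtain a morphism
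$$\kappa:Th(V^m)\sr D(T^m),$$
whose restriction to $Th(\OO^m)=B_+\wedge T^m$ is $\delta$.

\subsection{The total power of the fundamental class}

From now on $U\sr B$ is the covering $\A^r-0\sr B_r$. Then $V=\bigoplus_{j=0}^{l-1}\mathcal L^{\otimes j}$, so the Euler class of $V/\OO$ is $(l-1)!\,v^{l-1}=-v^{l-1}$. Let $t_m$ be the Thom class of $V^m$. By Proposition \ref{red}(1),
\begin{equation}\label{euler}
t_m|_{B_+\wedge T^m}=\sigma^m\,v^{m(l-1)}\qquad\mbox{for even $m$.}
\end{equation}
The next construction is that of \cite[\S5]{Red}, before restriction to the diagonal.

\begin{lemma}\label{power}
There is a class $\Pw_n\in H^{2nl,nl}(D(K_n))$ whose pull-back along $Th(V^n)\xrightarrow{\kappa}D(T^n)\sr D(K_n)$ is $t_n$.
\end{lemma}
\begin{proof}
Let $g:S\sr B$ and $Z\in L(\A^n)(S_g)$. \'Etale locally on $S$ choose an isomorphism of $S_g$ with $l$ copies of $S$. It identifies $Z$ with a sequence $Z_1,\dots,Z_l$ in $L(\A^n)(S)$, and $g^*V^n$ with $S\times(\A^n)^l$. Let $Z^\otimes$ be the finite correspondence
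$$S\xrightarrow{\ diag\ }S\times S^l\xrightarrow{1\otimes Z_1\otimes\dots\otimes Z_l}S\times(\A^n)^l=g^*V^n\longrightarrow V^n.$$
By the symmetry of the tensor product it does not depend on the choice. Since $L(V^n)$ is an \'etale sheaf, $Z^\otimes$ is defined over $S$ itself, naturally in $S$.

Let $K=L(V^n)/L(V^n-0)$, where $0$ is the zero section. The correspondence $Z^\otimes$ is linear in each $Z_i$, and it lies in $L(V^n-0)$ as soon as one of the $Z_i$ lies in $L(\A^n-0)$. By (\ref{stalk}), the rule $(g,Z)\mapsto Z^\otimes$ therefore defines a morphism $D(K_n)\sr K$. If $Z$ is the graph of a morphism $S_g\sr\A^n$, then $Z^\otimes$ is the graph of the corresponding morphism $S\sr V^n$. So the composition $Th(V^n)\sr D(K_n)\sr K$ is the canonical morphism.

By Proposition \ref{motcoh}(2), $t_n$ is given by a morphism $K\sr\zz/l(nl)[2nl]$ in $DM^{eff}_-(k)$. Forgetting transfers, we get a class on the space $K$ which restricts to $t_n$. Let $\Pw_n$ be its pull-back to $D(K_n)$.
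\end{proof}

\begin{lemma}\label{leading}
Let $n>0$ be even, $N=n(l-1)$ and $r>N$. Then in $H^{*,*}(B_+\wedge K_n)$
$$\delta^*\Pw_n=\sum_{\epsilon+i\le N}a_{\epsilon,i}\,u^\epsilon v^i,\qquad a_{\epsilon,i}\in H^{2n+2(N-i)-\epsilon,\ n+(N-i)-\epsilon}(K_n),$$
and $a_{0,N}=\iota_n$.
\end{lemma}
\begin{proof}
Expand $\delta^*\Pw_n$ by Lemma \ref{basis}. The coefficients with $\epsilon+i>N$ have weight $<n$ and vanish by Corollary \ref{effcor}. By Proposition \ref{red}(2), $a_{0,N}$ is a multiple of $\iota_n$. By Lemma \ref{power} and (\ref{euler}), the restriction of $\delta^*\Pw_n$ to $B_+\wedge T^n$ is $\sigma^nv^N$, so the multiple is $1$.
\end{proof}

\section{The smash square and the algebra of operations}\label{sec3}

\subsection{Classes of weight zero}

\begin{proposition}\label{key}
Let $W$ be a smooth scheme and $d\ge1$. Every $x\in\pi_{d,0}(R)(W)$ is a finite sum of products $x'\lambda$, where $\lambda\in\Lambda$ and $x'\in\pi_{*,*}(R)(W)$ has level $<d$.
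\end{proposition}
\begin{proof}
Put $X=S^d\wedge W_+$ and regard $x$ as an element of $R^{0,0}(X)$. There are an even $n>0$ and a morphism in the unstable homotopy category
$$f:T^{2n}\wedge X\sr K_n\wedge K_n\qquad\mbox{with}\qquad f^*(\iota_n\times\bar\iota_n)=\sigma^{2n}x.$$
Indeed, by (\ref{colim}) and compactness, $x$ comes from a stable morphism from $T^{2m}\wedge X$ to $K_m\wedge K_m$ for some $m$. By Proposition \ref{found}(3) it becomes a morphism of spaces after smashing with $T^j\wedge T^j$, for all large $j$. We then compose with two copies of the structure morphism $T^j\wedge K_m\sr K_{m+j}$.

Let $N=n(l-1)$ and take $B=B_r$ with $r>2N$. Let $\gamma$ be the composition
\begin{multline*}
Th(V^{2n})\wedge X\xrightarrow{\kappa\wedge1}D(T^{2n})\wedge X\xrightarrow{\ \alpha\ }D(T^{2n}\wedge X)\\
\xrightarrow{D(f)}D(K_n\wedge K_n)\xrightarrow{\ \mu\ }D(K_n)\wedge D(K_n),
\end{multline*}
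in which $D(f)$ is defined by Lemma \ref{invariance}. By the Thom isomorphism,
\begin{equation}\label{thom}
\gamma^*(\Pw_n\times\bar\Pw_n)=t_{2n}\,y\qquad\mbox{for some }y\in R^{0,0}(B_+\wedge X).
\end{equation}
We restrict this identity to two subspaces.

The first subspace is the fiber $Th(V^{2n}_b)\wedge X$ over the point $b$. There $\gamma$ factors through the morphism $\alpha$ of the covering $U_b\sr\Spec k$. The scheme $U_b\cong\mu_l$ is disconnected and $d\ge1$, so this restriction of $\gamma$ is zero by Lemma \ref{null}. Hence $y|_b=0$. In other words, the constant term of $y$ in the basis $u^\epsilon v^i$ is zero.

The second subspace is $B_+\wedge T^{2n}\wedge X$. There $\gamma$ is $\mu\circ D(f)\circ\delta=\mu\circ\delta\circ(1\wedge f)$. So the left hand side of (\ref{thom}) restricts to the pull-back along $1\wedge f$ of the product of $\delta^*\Pw_n$ and $\delta^*\bar\Pw_n$ on $B_+\wedge K_n\wedge K_n$. Using (\ref{euler}) and Lemma \ref{leading}, and cancelling $\sigma^{2n}$, we obtain
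\begin{equation}\label{quillen}
v^{2N}y=\sum_{\epsilon+i\le N,\ \ \epsilon'+j\le N}\pm\,x_{\epsilon,i,\epsilon',j}\ u^\epsilon v^i\,\bar u^{\epsilon'}\bar v^j,
\end{equation}
where $x_{\epsilon,i,\epsilon',j}\in R^{*,*}(X)$ is defined by $\sigma^{2n}x_{\epsilon,i,\epsilon',j}=f^*(a_{\epsilon,i}\times\bar a_{\epsilon',j})$. The bidegree $(p,q)$ of this class satisfies $p-q=2N-i-j$. As an element of $\pi_{*,*}(R)(W)$ it therefore has level $d-(2N-i-j)$. This is less than $d$ for all terms except the one with $i=j=N$, which is $x\,v^N\bar v^N$.

Now compare the coefficients of $v^{2N}$ in (\ref{quillen}). On the left we get the constant term of $y$, which is zero. By Lemma \ref{coaction} the term $x\,v^N\bar v^N$ contributes $x$. By Lemma \ref{ring} each of the other terms contributes a class of level $<d$ multiplied by an element of $\Lambda$. This is the required expression for $x$.
\end{proof}

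\subsection{The structure theorem and stable operations}

\begin{theorem}\label{free}
The morphism $\Phi:\bigvee_J\Sigma^{p_J,q_J}H\sr H\wedge H$ is an isomorphism in $SH$.
\end{theorem}
\begin{proof}
Let $C$ be the cone of $\Phi$. It is effective by Corollary \ref{effcor}. By Lemma \ref{inj}, $\upi_{a,b}(C)$ is the cokernel of $\Phi$ on $\upi_{a,b}$. We show by induction that $C\in SH_{\ge d}$ for all $d\ge1$, which implies that $C=0$.

The restriction of $\Phi$ to the summand with empty $J$ is $\eta_L$, and the other summands lie in $SH_{\ge0}$. So $C\in SH_{\ge1}$ by Lemma \ref{conn}.

Suppose that $C\in SH_{\ge d}$ with $d\ge1$. Then every element of $\pi_{*,*}(R)(W)$ of level $<d$ lies in the image of $\Phi$ locally on $W$. This image is closed under multiplication by $\Lambda$, so by Proposition \ref{key} the same holds for every element of $\pi_{d,0}(R)(W)$. Thus $\upi_{d,0}(C)=0$.

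The truncation $C_{\le d}$ now has $\upi_{a,0}=0$ for all $a$. By Nisnevich descent, $[\Sigma^{a,0}\Sigma^\infty W_+,C_{\le d}]=0$ for all $a$ and $W$. Hence every morphism from an effective spectrum to $C_{\le d}$ is zero. In particular the morphism $C\sr C_{\le d}$ is zero. It is an isomorphism on all homotopy sheaves of level $d$, so these vanish, and $C\in SH_{\ge d+1}$.
\end{proof}

\begin{theorem}\label{main}
Let $k$ be a perfect field, for instance a field of characteristic zero, and let $l$ be a prime invertible in $k$. Then the inclusion $\St\subset M^{*,*}$ of the motivic Steenrod algebra in the algebra of all bistable operations is an equality.
\end{theorem}
\begin{proof}
Let $\theta\in M^{p,q}$. The element $\langle\theta,J\rangle$ has weight $q-q_J$, so it is zero for all but finitely many $J$. Put
$$\theta'=\theta-\sum_J\langle\theta,J\rangle\,\theta_J,$$
where $\theta_J\in\St$ is the Milnor basis. Then $\langle\theta',J\rangle=0$ for all $J$. By (\ref{eval}), the $H$-linear morphism $\hat\theta'$ vanishes on every $\omega_J$, that is, $\hat\theta'\circ\Phi=0$. By Theorem \ref{free}, $\hat\theta'=0$. Hence $\theta'=0$ and $\theta\in\St$.
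\end{proof}

\begin{remark}\rm
The last argument applies to any morphism of spectra which induces the zero operation. So we also have $[H,\Sigma^{*,*}H]=\St$.
\end{remark}

\section{Appendix}

Here we state the results which were quoted in the text. As before, $k$ is perfect and $l$ is invertible in $k$.

\subsection{Motivic homotopy theory}

\begin{proposition}[{\cite[\S\S2.2,\,2.3,\,3.2]{MV}, \cite[\S5]{ICM}}]\label{found}
\mbox{}
\begin{enumerate}
\item The $\af$-equivalences of spaces are closed under smash products and filtered colimits. A morphism which is an $\af$-equivalence in each simplicial degree is an $\af$-equivalence. An $\af$-localization $Y\sr Y_{loc}$ is obtained by iterating $Sing$ and simplicially fibrant replacement and passing to filtered colimits. It takes $\af$-equivalences to local equivalences.
\item For a closed embedding $Z\subset W$ of smooth schemes, $W/(W-Z)$ is $\af$-equivalent to the Thom space of the normal bundle.
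\item The spectra $\Sigma^{a,b}\Sigma^\infty W_+$ are compact generators of $SH$. For a space of the form $X=T^m\wedge S^d\wedge W_+$ and any space $Y$, the group $[\Sigma^\infty X,\Sigma^\infty Y]$ is the colimit over $j$ of the sets of morphisms $T^j\wedge X\sr T^j\wedge Y$ in the unstable homotopy category.
\end{enumerate}
\end{proposition}

\begin{theorem}[{Morel \cite{Mor1,Mor2}; see also \cite[\S2]{Hoy}}]\label{morel}
The category $SH$ has a $t$-structure in which $SH_{\ge d}$ (resp.\ $SH_{\le d}$) consists of the spectra whose homotopy sheaves of level $<d$ (resp.\ $>d$) vanish. The sphere lies in $SH_{\ge0}$, and $SH_{\ge d}\wedge SH_{\ge e}\subset SH_{\ge d+e}$. A homotopy sheaf which vanishes on all finitely generated fields over $k$ is zero, and a spectrum all of whose homotopy sheaves vanish is zero.
\end{theorem}

\subsection{Motivic cohomology and the Steenrod algebra}

\begin{proposition}[{\cite[Lectures 3--6,\,13,\,14]{MVW}}]\label{motcoh}
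\mbox{}
\begin{enumerate}
\item For a connected smooth $W$ one has $H^{*,q}(W_+)=0$ for $q<0$, $H^{0,0}(W_+)=\zz/l$ and $H^{1,1}(W_+)=H^1_{et}(W,\mu_l)$. The cohomology $H^{p,q}$ of a field is zero for $p>q$, and is its Milnor group $K^M_q/l$ for $p=q$.
\item The presheaves $L(W)$ are \'etale sheaves. For an open $W'\subset W$, the group $H^{p,q}(W/W')$ is the group of morphisms $L(W)/L(W')\sr\zz/l(q)[p]$ in $DM^{eff}_-(k)$, taken with coefficients in $\zz/l$.
\end{enumerate}
\end{proposition}

\begin{proposition}[\cite{Red}]\label{red}
\mbox{}
\begin{enumerate}
\item {\rm(\S4)} Vector bundles have natural Thom classes and multiplicative Euler classes, and the Thom class of $\OO^m$ is $\sigma^m$. For a subbundle $V'\subset V$, the Thom class of $V$ restricts on $Th(V')$ to the Thom class of $V'$ times the Euler class of $V/V'$.
\item {\rm(\S3)} For $n>0$ the group $H^{2n,n}(K_n)$ is $\zz/l$, generated by $\iota_n$.
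\item {\rm(\S6)} For $l=2$ one has $u^2=\tau v+\rho u$, where $\tau\in H^{0,1}$ and $\rho\in H^{1,1}$ are the classes defined by $-1$.
\item {\rm(\S\S12,\,13)} There are operations $\theta_J\in\mathcal A^{p_J,q_J}$ such that $\langle\theta_J,J\rangle=1$ and $\langle\theta_J,J'\rangle=0$ for $J'\ne J$.
\end{enumerate}
\end{proposition}

Statement (2) is the fact which gives $P^0=Id$ in \cite{Red}. Statement (4) concerns only the subalgebra $\St$, and translates as follows. The coaction of the dual of $\St$ is multiplicative, and on $u$ and $v$ it is given by the formulas of Lemma \ref{coaction}. So the Milnor monomial of index $J$ in that dual is, up to sign, the functional $\langle-,J\rangle$ of Definition \ref{pairing}. It is proved in \cite{Red}, by Milnor's triangularity argument, that these monomials form a basis. Up to sign, the $\theta_J$ are the dual basis.

\end{document}
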